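\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\sign}{sign}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\title[Coisotropic submanifolds of codimension two]
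{Coisotropic submanifolds of codimension two: existence and spherical leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which closed manifolds are coisotropic submanifolds of codimension two
in some symplectic or l.c.s.~manifold, that is, which of them carry a closed
$2$-form of constant corank two with values in a flat line bundle.
If the line bundle has non-trivial holonomy, the existence $h$-principle holds
with no further condition.
In the symplectic case it fails: we prove a sharp inequality of Milnor--Wood type
which can only be violated in the presence of spherical leaves.
Conversely, one formal spherical leaf restores the $h$-principle, subject only to
the vanishing of the top power of the cohomology class.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A transitive Jacobi manifold of even dimension is a manifold $M$ with a flat line
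bundle $L$ and a closed non-degenerate $L$-valued $2$-form $\omega$~\cite{Ki}.
It is locally conformal symplectic (l.c.s.), and it is symplectic when $L$ is
trivial as a flat bundle.
A submanifold $S$ of codimension $k$ is coisotropic precisely when $\omega|_S$ has
constant corank $k$.
Conversely, every closed $2$-form of constant rank arises in this
way~\cite{Go,LO}.

Much is known about the coisotropic submanifolds close to a given one.
Their formal deformation theory is governed by an
$L_\infty$-algebra~\cite{OP,LO,LOTV}, and their smooth deformation theory by the
BFV-complex, constructed by Sch\"atz~\cite{Sch} for Poisson manifolds and by L\^e,
Tortorella and Vitagliano~\cite{LTV} for Jacobi manifolds.
These tools start from a coisotropic submanifold which is already there.
This paper is about the question that comes before: which closed manifolds are
coisotropic submanifolds, and with which topological invariants?

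For hypersurfaces the answer is due to McDuff~\cite{McD} (see
also~\cite{EM,HW}): every $2$-form of corank one is homotopic to a closed one in
any cohomology class.
Codimension two is the first case in which being coisotropic is a differential
equation.
It is also the codimension of the obstructed examples in~\cite{Z,OP,LTV}.
Here the characteristic foliation has two-dimensional leaves.
Thurston~\cite{Th} proved that every $2$-plane field on a manifold of dimension at
least four is homotopic to a foliation (see~\cite{MV} for a detailed account).
However, his foliations contain Reeb components, and the construction gives no
transverse symplectic form.
We know of no general existence theorem in the literature for closed $2$-forms of
corank two on closed manifolds.

Our main result is such a theorem (Theorem~\ref{theor:existence}).
Let $S$ be closed, connected and oriented, of dimension $2q+2\geq4$.
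Let $\tau$ be a $2$-form of constant rank $2q$ with values in an oriented flat line
bundle $\ell$, and let $a\in H^2(S;\ell)$.
If $\ell$ has non-trivial holonomy, then $\tau$ is always homotopic to a closed form
of rank $2q$ in the class $a$.
If $\ell$ is trivial, the same is true provided that $a^{q+1}=0$ and that $S$
contains one $2$-sphere with the characteristic numbers of a spherical leaf.

The sphere cannot be dispensed with.
Let $e$ be the Euler class of $\ker\tau$, and let $c$ be the first Chern class of
$TS/\ker\tau$.
We prove (Theorem~\ref{theor:inequality}) that a real closed form of rank $2q$
without spherical leaves satisfies the sharp inequality
\begin{equation}
\label{eq:intro}
2\,|\langle c\,a^q,[S]\rangle|\leq-q\,\langle e\,a^q,[S]\rangle .
\end{equation}
Together, the two theorems give necessary and sufficient conditions for existence in
the l.c.s.~case, and in the symplectic case whenever~\eqref{eq:intro} fails
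(Corollary~\ref{cor:iff}).
They also give an $h$-principle for coisotropic immersions, and an obstruction to
representing a homology class by an embedded coisotropic submanifold.
For instance, on a compact K\"ahler manifold with $\pi_2=0$ no non-zero class of
type $(1,1)$ is dual to one.

Several ingredients of the proofs are borrowed.
From Thurston we take the strategy of concentrating the failure of integrability in
finitely many holes, and of treating the holes through the perfectness of a
diffeomorphism group; here this is Banyaga's theorem~\cite{Ba}.
The first step uses convex integration in the manner of~\cite{McD}.
What is new is the way the holes are removed.
They are not filled one at a time.
They are grouped in pairs of opposite monodromy, and each pair is joined to a fixed
local model which absorbs it.
The model is built on a round handle~\cite{As}, and its r\^ole is similar to that of
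an overtwisted disc~\cite{BEM}.
That a non-trivial Lee class is a source of flexibility is known from~\cite{EMu,BM}.
Finally, the non-negativity of the right-hand side of~\eqref{eq:intro} is a theorem
of Connes~\cite{Co1} (see also~\cite{Gh}), and for a single compact leaf the
inequality is the classical one of~\cite{Mi,DT}.
We derive~\eqref{eq:intro} from Connes' index theorem; the use of an index theorem
for flat symplectic bundles goes back to Lusztig~\cite{Lu}.

Two questions are left open.
We do not decide existence in the symplectic case when~\eqref{eq:intro} holds and
there is no formal spherical leaf.
Moreover, in a prescribed ambient manifold our existence result gives immersions,
not embeddings.

The paper is organized as follows.
Section~\ref{sec:prelim} fixes the terminology and introduces boxes and their
monodromy.
Section~\ref{sec:existence} states and proves the existence theorem.
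Section~\ref{sec:spheres} proves the inequality and draws the consequences for
coisotropic submanifolds.
Section~\ref{sec:examples} contains examples.
Three local lemmas are deferred to Appendix~\ref{app:technical}.

\section{Presymplectic forms of corank two}
\label{sec:prelim}

Throughout the paper $q\geq1$, $S$ is a closed connected oriented manifold of
dimension $2q+2$, and $\ell\to S$ is an oriented flat real line bundle.
The differential of $\ell$-valued forms is denoted by $d$.
A positive flat section of $\ell$ over a subset identifies $\ell$-valued forms with
real ones there.
We call $\ell$ \emph{trivial} if its holonomy is trivial, and in this case we always
use one global flat section.
The standard symplectic form of $\bbR^{2q}$ is $\omega_0$.

\subsection{Formal presymplectic forms}

\begin{definition}
A \emph{formal presymplectic form} is a form $\tau\in\Omega^2(S;\ell)$ of constant
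rank $2q$.
It is \emph{presymplectic} if $d\tau=0$.
Homotopies are always through formal presymplectic forms.
\end{definition}

Put $E=\ker\tau$ and $N=TS/E$.
The bundle $N$ is conformally symplectic, hence oriented, and we orient $E$ so that
$E\oplus N$ has the orientation of $S$.
We write $e(\tau)$ for the Euler class of $E$ and $c(\tau)$ for the first Chern class
of $N$.
If $\tau$ is closed, $E$ is tangent to the \emph{characteristic foliation}.

\begin{remark}
\label{rem:gotay}
A submanifold of codimension two in an l.c.s.~manifold is coisotropic iff the
l.c.s.~form restricts to a presymplectic form on it.
Conversely, a presymplectic form on $S$ extends to an l.c.s.~form on a neighborhood
of the zero section of $E^*\otimes\ell$, which is symplectic when $\ell$ is
trivial~\cite{Go,LO}.
\end{remark}

\begin{remark}
\label{rem:homotopy}
Up to homotopy, formal presymplectic forms are the sections of a bundle with fibre
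$SO(2q+2)/(SO(2)\times U(q))$.
This space is simply connected, and its $\pi_2$ injects into
$\pi_1(SO(2)\times U(q))=\bbZ^2$.
Hence on a ball there is one homotopy class of such forms, and on
$S^2\times\bbR^{2q}$ the homotopy class is determined by $e$ and $c$.
\end{remark}

Given a Riemannian metric, a $2$-form $\sigma$ has singular values
$\nu_1\leq\dots\leq\nu_{q+1}$, each occurring twice.
We call $\sigma$ \emph{split} if $\nu_1<\nu_2$ everywhere.
Replacing $\nu_1$ by zero defines a retraction $\pi$ of split forms onto formal
presymplectic forms.
For any $2$-form we put $K(\sigma):=\supp\sigma^{q+1}$.

\subsection{Boxes and their monodromy}

Let $D=\{v=(s,t)\in\bbR^2:|v|^2\leq2\}$, and let $(T,\omega)$ be a compact connected
symplectic manifold of dimension $2q$ with non-empty boundary.
Points of $T$ are denoted by $z$.
A \emph{connection} on $D\times T$ is a $1$-form $A=F\,ds+G\,dt$ whose coefficients
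vanish near $D\times\partial T$.
The closed form $\sigma_A:=\omega+dA$ is symplectic on the fibres $\{v\}\times T$.
Their orthogonal complement is spanned by $\partial_s+X_F$ and $\partial_t+X_G$,
where $\iota_{X_F}\omega=d_zF$.
So parallel transport is Hamiltonian.
The \emph{curvature} of $A$ is
\begin{equation*}
\rho=\partial_sG-\partial_tF-\omega(X_F,X_G).
\end{equation*}
The form $\sigma_A^\flat:=\sigma_A-\rho\,ds\wedge dt$ has rank $2q$, and $\sigma_A$
has rank $2q$ exactly where $\rho=0$.
The equation $\rho=0$ is the local coisotropy equation in codimension two; its
contact counterpart appears in~\cite[Section~7]{LTV} as the obstruction to a BRST
charge.

Let $\calG(T)$ be the group of homotopy classes, with fixed ends, of Hamiltonian
isotopies of $T$ starting at the identity and generated by Hamiltonians $H_r$
supported in $\Int T$.
The \emph{Calabi homomorphism} $\Cal:\calG(T)\to\bbR$ is given by
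$\int_0^1\int_TH_r\,\omega^q\,dr$.
If $A$ is flat near $\partial D\times T$, parallel transport around $\partial D$ from
a base point defines its \emph{monodromy} $\psi_A\in\calG(T)$.
By Stokes' theorem,
\begin{equation}
\label{eq:stokes}
\int_{D\times T}\sigma_A^{q+1}=(q+1)\int_{\partial D\times T}A\wedge\omega^q
=(q+1)\Cal(\psi_A).
\end{equation}

In the following, a \emph{ball} $B$ is a closed round ball in
$(\bbR^{2q},\omega_0)$.
A symplectic embedding $i:B\to T$ induces a homomorphism
$i_*:\calG(B)\to\calG(T)$ which preserves $\Cal$.

\begin{theorem}[Banyaga~\cite{Ba,Ba2}]
\label{theor:banyaga}
The group $\calG(T)$ is generated by the subgroups $i_*\calG(B)$, where $i$ ranges
over the symplectic embeddings of balls in $\Int T$.
The kernel of $\Cal:\calG(B)\to\bbR$ is perfect.
\end{theorem}

\begin{definition}
Let $\sigma\in\Omega^2(S;\ell)$ be closed.
A \emph{box} for $\sigma$ is an embedding $j:D\times T\to S$, with a positive flat
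section of $\ell$ over its image, such that $j^*\sigma=\sigma_A$ for a connection $A$
which is flat near $\partial D\times T$.
Its monodromy is computed with the orientation of $D$ for which $j$ preserves
orientations.
A \emph{system of boxes} is a finite family of disjoint boxes outside which $\sigma$
has rank $2q$.
Given such a system, $\sigma^\flat$ is the formal presymplectic form equal to
$\sigma_A^\flat$ in each box and to $\sigma$ elsewhere.
\end{definition}

\begin{lemma}
\label{lem:gauge}
Consider a box of a system, with connection $A$.
Let $A'$ be a connection which is flat near $\partial D\times T$ and has the same
monodromy.
Then we can change $\sigma$ inside the box so that, after a fibre preserving
reparametrization, the connection becomes $A'$.
The cohomology class of $\sigma$ and the homotopy class of $\sigma^\flat$ do not
change.
\end{lemma}

\begin{proof}
Take a collar of $\partial D$ over which both connections are flat.
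Let $P_\gamma$ and $P'_\gamma$ be the two parallel transports along a path $\gamma$
in the collar from the base point to $v$.
Since the monodromies agree in $\calG(T)$, the Hamiltonian diffeomorphism
$\Psi_v=P'_\gamma P_\gamma^{-1}$ depends only on $v$, and the loop
$\Psi|_{\partial D}$ is contractible.
After shrinking the collar, extend $\Psi$ smoothly over $D$, and put
$\Phi(v,z)=(v,\Psi_v(z))$.

The form $\Phi^*\sigma_{A'}$ restricts to $\omega$ on the fibres.
Its horizontal distribution is that of a connection $A''$, and $A''=A$ over the
collar.
So $\Phi^*\sigma_{A'}-\sigma_{A''}$ is a multiple of $ds\wedge dt$.
This difference is closed and vanishes near $D\times\partial T$, hence it is zero.
Now replace $A$ by $A''$.
The segment joining them is constant near the boundary of the box, which proves the
last assertion.
\end{proof}

\section{Existence of presymplectic forms}
\label{sec:existence}

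\subsection{The existence $h$-principle: the statement}

\begin{definition}
Let $\ell$ be trivial, let $\tau$ be a formal presymplectic form, and let
$a\in H^2(S;\bbR)$.
A \emph{formal spherical leaf} of $(\tau,a)$ is an embedded oriented $2$-sphere
$\Sigma\subset S$ with trivial normal bundle such that
\begin{equation}
\label{eq:sphere}
\langle e(\tau),\Sigma\rangle=2,\qquad
\langle c(\tau),\Sigma\rangle=0,\qquad
\langle a,\Sigma\rangle=0.
\end{equation}
\end{definition}

\begin{remark}
\label{rem:sphere}
A spherical leaf of a presymplectic form $\sigma$ is a formal spherical leaf of
$(\sigma,[\sigma])$, because its normal bundle is symplectically trivialized by the
Bott connection.
If $q\geq2$, every class in $\pi_2(S)$ satisfying~\eqref{eq:sphere} is represented by
a formal spherical leaf.
Indeed, it is represented by an embedded sphere, whose normal bundle has rank at
least four and $w_2=0$.
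\end{remark}

\begin{theorem}[Existence]
\label{theor:existence}
Let $\tau$ be a formal presymplectic form on $S$, and let $a\in H^2(S;\ell)$.
Assume that one of the following conditions holds:
\begin{enumerate}
\item $\ell$ has non-trivial holonomy;
\item $\ell$ is trivial, $a^{q+1}=0$, and $(\tau,a)$ has a formal spherical leaf.
\end{enumerate}
Then $\tau$ is homotopic to a presymplectic form in the class $a$.
In particular, $S$ is a coisotropic submanifold of codimension two in an
l.c.s.~manifold, which is symplectic in case (2).
\end{theorem}

The proof is given at the end of this section, after two reductions and the
construction of two local models.

\subsection{A first reduction: boxes}

\begin{proposition}
\label{prop:boxes}
Let $Z\subset S$ be compact, and assume that $\tau$ agrees near $Z$ with a closed
form $\sigma_0$ on $S$ in the class $a$.
Then there are a closed form $\sigma$ in the class $a$, equal to $\tau$ near $Z$, and
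a system of boxes for $\sigma$ disjoint from $Z$, such that $\sigma^\flat$ is
homotopic to $\tau$.
\end{proposition}

\begin{proof}
{\sc First step.}
Fix metrics on $S$ and on $\ell$.
The condition that $\sigma_0+d\alpha$ be split is an open first order relation on
$\alpha\in\Omega^1(S;\ell)$.
Along a principal subspace of jets, $d\alpha$ changes by $u\wedge\eta$, where the
covector $u$ is fixed and $\eta$ is arbitrary.
So the relation is ample by Lemma~\ref{lem:ample}.
Open ample relations satisfy the $h$-principle, relative to any closed set near which
the formal solution is holonomic~\cite[\S2.4]{Gr}, \cite[Chapter~18]{EM}.
We obtain a closed split form $\sigma_1$ in the class $a$, equal to $\tau$ near $Z$,
such that $\tau_1:=\pi(\sigma_1)$ is homotopic to $\tau$.

Let $E=\ker\tau_1$.
The difference $\sigma_1-\tau_1$ is annihilated by $E^\perp$.
Fix $\eps>0$, to be chosen in terms of $q$ only.
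We change the metric, keeping $E$ and $E^\perp$ orthogonal.
On $E^\perp$ we make it compatible with $\tau_1$, and on $E$ we multiply it by a
constant so large that $|\sigma_1-\tau_1|\leq\eps$.

{\sc Second step.}
On $\bbR^2\times\bbR^{2q}$ consider the linear coordinates $s$, $s+t$,
$s+z_1,\dots,s+z_{2q}$.
Let $P$ be the parallelepiped on which all of them have absolute value at most
$3\delta$.
It contains the ball of radius $2\delta$ and lies inside the ball of radius
$R\delta$, with $R=R(q)$.
For $\delta$ small, every $p\in S$ has a normal chart $(s,t,z)$ of radius $2R\delta$
which distorts lengths by a factor less than $2$ and in which
$|\tau_1-\omega_0|\leq\eps$.
Here $\ell$ is trivialized by the positive flat section of norm one at $p$.

Take the charts centered at the points of a maximal $\delta$-separated subset of $S$,
and let $P_1,\dots,P_m$ be their parallelepipeds.
These cover $S$.
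By volume comparison, each chart meets a number of others bounded in terms of $q$.
So the charts can be colored with a number of colors depending only on $q$, in such
a way that charts of the same color are disjoint.

We now apply Lemma~\ref{lem:cauchy} to all the faces of all the $P_i$, treating at the
same time corresponding faces in charts of the same color.
At each round we take the modification to be supported so close to the current set
$K(\sigma)$ that it avoids $Z$ and the faces already treated.
The number of rounds depends only on $q$, and each round multiplies the bound on
$|\sigma-\tau_1|$ by a constant depending only on $q$.
So, if $\eps$ is small, all the rounds can be performed, and so can the two further
rounds below, while $|\sigma-\tau_1|$ stays as small as we need.
We obtain a form $\sigma$ such that $K(\sigma)$ avoids $Z$ and all the
$\partial P_i$.

{\sc Third step.}
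The sets $K_i=K(\sigma)\cap P_i\smallsetminus(P_1\cup\dots\cup P_{i-1})$ are compact
and disjoint.
Choose $d_0>0$ such that their $10d_0$-neighborhoods, taken in the respective charts,
lie in these charts, are disjoint, and avoid $Z$.
Fix $i$, and divide the $(s,t)$-plane into squares of side $d_0/2$.
Apply Lemma~\ref{lem:cauchy} twice more, first to the walls $s=\mathrm{const}$ and
then to the walls $t=\mathrm{const}$.
We can arrange that the part of $K(\sigma)$ near $K_i$ stays within distance $d_0$ of
$K_i$, and projects to the interiors of the squares.

Let $K'$ be the portion of this part lying over one square.
Choose a smooth convex disc $D'$ in the open square whose interior contains the
center of the square and the projection of $K'$.
Take this center as the origin of the $(s,t)$-plane.
In the fibre $\bbR^{2q}$ over it, choose a compact smooth domain $T$ which contains
the $d_0$-neighborhood of the projection of $K'$ and is contained in its
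$2d_0$-neighborhood.
The fibres $(s,t)=\mathrm{const}$ are symplectic for $\sigma$, and their orthogonal
complements have slope at most one.
Hence parallel transport along rays moves $z$ by less than $d_0/2$.
It therefore defines an embedding of $D'\times T$ into the $10d_0$-neighborhood of
$K_i$.
The image meets $K(\sigma)$ exactly in $K'$, which lies in its interior.

Write $\sigma=\sigma^\flat+\rho\,ds\wedge dt$, with $\sigma^\flat$ of rank $2q$.
In the new coordinates on $D'\times T$ the field $s\partial_s+t\partial_t$ is
horizontal, so its contraction with $\sigma$ is $\rho\,(s\,dt-t\,ds)$.
The radial homotopy formula gives
\begin{equation*}
\sigma=\sigma|_T+dA,\qquad
A=\Big(\int_0^1r\rho(rv,z)\,dr\Big)(s\,dt-t\,ds),
\end{equation*}
and $A$ vanishes near $D'\times\partial T$.
Thus each component of $T$ gives a box.
All these boxes are disjoint and form a system.
Finally, $\sigma^\flat$ is so close to $\tau_1$ that the segment joining them consists
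of split forms.
Its image under $\pi$ is the required homotopy.
\end{proof}

\subsection{A second reduction: pairs of holes}

On $D$ let $\theta$ be the angular coordinate, and put
\begin{equation*}
y=|v|^2-1\in[-1,1].
\end{equation*}
Fix a function $\kappa(y)$ which vanishes for $y\leq4/5$ and equals $1$ for
$y\geq9/10$.

\begin{definition}
Let $B$ be a ball, and let $H:S^1\times B\to\bbR$ be supported in $S^1\times\Int B$.
A \emph{hole with data $(B,H)$} is a box $j:D\times B\to S$ with connection
$\kappa H\,d\theta$.
It is \emph{positive} or \emph{negative} according as $j$ preserves or reverses the
standard orientation.
A \emph{pair} consists of a positive and a negative hole with the same data, whose
flat sections are obtained from each other by parallel transport along some path
in $S$.
\end{definition}

Every $\psi\in\calG(B)$ is the monodromy of a positive hole with suitable data.
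A negative hole with the same data has monodromy $\psi^{-1}$.

\begin{lemma}
\label{lem:split}
Assume that the monodromy of a box of a system is a product of factors
$(i_m)_*\psi_m^{\pm1}$, where $\psi_m\in\calG(B_m)$ is generated by $H_m$ and
$i_m:B_m\to\Int T$ is a symplectic embedding.
Then, after changing $\sigma$ inside the box, we can replace the box by one hole for
each factor, with data $(B_m,H_m)$, the indicated sign, and the flat section of the
box.
The class of $\sigma$ and the homotopy class of $\sigma^\flat$ do not change.
\end{lemma}

\begin{proof}
Choose disjoint arcs $I_m\subset S^1$, in the order of the factors.
Choose a Hamiltonian $H(\theta,z)$ which vanishes for $\theta$ outside these arcs and
which, on $I_m$, is supported in $i_m(\Int B_m)$ and generates the $m$-th factor.
By Lemma~\ref{lem:gauge} we may assume that the connection is $\kappa H\,d\theta$.
Its curvature is supported over the disjoint rectangles
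$\{4/5\leq y\leq9/10,\ \theta\in I_m\}$.
Enlarge them slightly to disjoint discs $D_m$, based on their inner sides.
Then $D_m\times B_m$ is a box with monodromy $\psi_m^{\pm1}$.
Its fibres lie in those of the original box, so $\sigma^\flat$ is unchanged.
Apply Lemma~\ref{lem:gauge} to each of these boxes.
\end{proof}

\begin{proposition}
\label{prop:pairs}
Let $\sigma$ be a closed form with a system of boxes.
If $\ell$ is trivial, assume that $\int_S\sigma^{q+1}=0$.
Then we can change $\sigma$ inside the boxes, without changing its class or the
homotopy class of $\sigma^\flat$, so that it has a system of boxes consisting of
pairs of holes.
\end{proposition}

\begin{proof}
By Theorem~\ref{theor:banyaga} and Lemma~\ref{lem:split}, we may assume that the boxes
are holes, over balls $B_1,\dots,B_n$ centered at the origin, with monodromies
$\psi_1,\dots,\psi_n$.
Put $c_m=\Cal(\psi_m)$.
Fix a concentric ball $B_0$ smaller than all of them, and a Hamiltonian $H_0$
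supported in $\Int B_0$ with $\int H_0\,\omega_0^q=1$.
Let $\zeta^b$ be its flow up to time $b$, so that $\Cal(\zeta^b)=b$.

A commutator $\psi\,\phi\,\psi^{-1}\phi^{-1}$ in $\calG(B_m)$ is the product of $\psi$
and $(\phi_1)_*\psi^{-1}$, where $\phi_1$ is the end point of the isotopy $\phi$.
By Lemma~\ref{lem:split} it gives a pair.
So, by Theorem~\ref{theor:banyaga}, it is enough to factorize each $\psi_m$ up to an
element of $\ker\Cal$, in such a way that the factors can be grouped in pairs.

Assume that $\ell$ is trivial.
Then $\sum c_m=0$ by~\eqref{eq:stokes}.
Put $b_m=c_1+\dots+c_m$, so that $b_0=b_n=0$.
Up to $\ker\Cal$ we have $\psi_m=\zeta^{b_m}(\zeta^{b_{m-1}})^{-1}$.
We pair the two occurrences of $\zeta^{b_m}$, for $0<m<n$.

Otherwise, let $k<1$ be the holonomy of a loop.
Let $\zeta_k^b$ be the flow of $kH_0(z/\sqrt k)$ on $\sqrt kB_0$.
Its Calabi invariant is $k^{q+1}b$.
So, up to $\ker\Cal$, we have $\psi_m=\zeta^b(\zeta_k^b)^{-1}$ with
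$b=c_m/(1-k^{q+1})$.
Reparametrize the hole of the second factor by the dilation $z\mapsto\sqrt kz$, and
multiply its flat section by $k$.
It then has the same data as the hole of the first factor.
The two flat sections are related by parallel transport around the loop, so the two
holes form a pair.
\end{proof}

\subsection{Two absorbers}

On $\bbR^3=\bbR\times\bbR^2$, with coordinates $(x,v)$, put
\begin{equation*}
g=x^2-y^2,\qquad y=|v|^2-1.
\end{equation*}
The critical points of $g$ are the origin, where $g=-1$, and the circle $x=y=0$.
Fix a function $\mu(x,y)$ supported in $\{x^2+y^2<1/4\}$, with $\mu(0,0)\neq0$.

\begin{lemma}
\label{lem:model}
Let $T\subset\bbR^{2q}$ be a domain, and let $f:T\to\bbR$ be a submersion.
The closed form
\begin{equation*}
\sigma_f:=\omega_0+\mu\,dx\wedge dy
\end{equation*}
has constant rank $2q$ on the hypersurface
$\{g=f\}\subset(\bbR^3\smallsetminus0)\times T$.
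\end{lemma}

\begin{proof}
Outside the support of $\mu$ the hypersurface projects submersively to $T$, and
$\sigma_f$ is the pull-back of $\omega_0$.
Near the support of $\mu$ we can use $(x,y,\theta)$ as coordinates on $\bbR^3$.
There $\sigma_f$ is pulled back from the hypersurface $\{x^2-y^2=f\}$ of
$\bbR^2\times T$, which has dimension $2q+1$.
So the rank is at most $2q$.
On $\bbR^2\times T$ we have
\begin{equation*}
\sigma_f^q\wedge d(g-f)=\omega_0^q\wedge dg
-q\mu\,dx\wedge dy\wedge\omega_0^{q-1}\wedge df .
\end{equation*}
The two terms cannot cancel.
The first is non-zero for $(x,y)\neq0$, and the second for $(x,y)=0$.
So the rank is $2q$.
\end{proof}

From now on $f\geq-1/2$.
The \emph{first model} over $T$ is
\begin{equation*}
W_f=\{(x,v,z)\in\bbR\times D\times T:\ g(x,v)=f(z)\}.
\end{equation*}
Where $|y|\geq3/4$ we have $x\neq0$.
So each of the four \emph{ends} $\{\pm x>0,\ \pm y\geq3/4\}$ is parametrized by
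$(v,z)$, independently of $f$, and $\sigma_f=\omega_0$ on it.
The two copies of $\partial D\times T$ at $y=1$ are the \emph{rims} of $W_f$.

To define the \emph{second model} $\widehat W_f$, let $\Pi$ be the cylinder
$[0,1]\times S^1$ with an open disc removed from its interior.
Let $\theta:\Pi\to S^1$ be a map which is the projection near $\{0,1\}\times S^1$ and
is constant near the third boundary circle.
Take two copies of $W_f\smallsetminus\{x<0,\ y<-9/10\}$, and glue them along
$\{x<0,\ y=1\}$ to the two sides $\{0,1\}\times S^1\times T$ of $\Pi\times T$,
matching $\theta$ and $z$.
Extend $\sigma_f$ by $\omega_0$ on $\Pi\times T$.
The \emph{rims} of $\widehat W_f$ are the two copies of $\{x>0,\ y=1\}$.

Both models are presymplectic, and the shape of the hyperbolas $x^2-y^2=f$ shows the
following.
\begin{itemize}
\item Over $\{f\geq1/4\}$ we have $\sigma_f=\omega_0$, and the rims lie in two
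different components, the \emph{sheets}.
Each sheet is parametrized by $(v,z)\in D\times\{f\geq1/4\}$, and the two
parametrizations have opposite orientations.
In $\widehat W_f$ there is a third component, the \emph{reservoir}, formed by
$\Pi\times T$ and the parts with $x<0$.
\item Over $\{f\leq-1/4\}$ we again have $\sigma_f=\omega_0$, but the rims lie in the
same component, the \emph{neck}.
It consists of the points with $y>0$, together with $\Pi\times T$ in the second model.
The map $\theta$ is defined on all of it.
The leaves with $y<0$ are spheres in $W_f$ and discs in $\widehat W_f$.
\end{itemize}

\begin{definition}
Let $Q\subset\bbR^{2q-1}$ be a closed cube, let $U=[-1/2,1]\times Q$, and let $f=z_1$.
An \emph{absorber of the first kind} is the model $W_f$ over $U$.
An \emph{absorber of the second kind} is the model $\widehat W_f$ over $U$, together
with its reservoir over $[1,3]\times Q$.
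We say that $\sigma$ \emph{contains} an absorber if a neighborhood of the absorber,
with $\sigma_f$ extended by the same formulas, is embedded in $S$ so that $\sigma$
pulls back to $\sigma_f$ for some positive flat section of $\ell$.
\end{definition}

\begin{remark}
\label{rem:topology}
An absorber of the first kind is $C\times Q$, where $C\subset\bbR^3$ is obtained by
rotating the octagon $\{-1/2\leq x^2-y^2\leq1,\ |y|\leq1\}$ about the line $y=-1$.
The octagon meets this line in two sides.
Removing $\{x<0,\ y<-9/10\}$ leaves only one of them, and so turns $C$ into a
$3$-ball.
Hence the second model over $U$ is $Q$ times the union of $\Pi\times[-1/2,1]$ and two
$2$-handles, attached along two boundary circles of $\Pi$.
This union is a $3$-ball, and the prolongation of the reservoir only adds a collar.
So an absorber of the second kind is a ball with corners.
Absorbers of both kinds have connected boundary.
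\end{remark}

\begin{proposition}
\label{prop:insert}
In case (2) of Theorem~\ref{theor:existence}, $\tau$ is homotopic to a form which
contains an absorber of the first kind and agrees near it with a closed form on $S$
in the class $a$.
In case (1) the same holds with an absorber of the second kind.
\end{proposition}

\begin{proof}
In case (1), embed in $S$ an open ball containing the absorber, and use
Remark~\ref{rem:homotopy} and the Poincar\'e Lemma.

In case (2), consider the hypersurface
$\calO=\{g=z_1\}\subset(\bbR^3\smallsetminus0)\times\bbR^{2q}$ of
Lemma~\ref{lem:model}, which contains the absorber.
It is diffeomorphic to $S^2\times\bbR^{2q}$, and its spherical leaves over
$z_1=-1/2$ generate $\pi_2(\calO)$.
Identify $\calO$ with a tubular neighborhood of the formal spherical leaf $\Sigma$.
The reflection in $z_2$ reverses the orientation of $\calO$ and acts trivially on
$\pi_2$.
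So we may assume that these leaves, oriented by our convention, are homotopic to
$\Sigma$.
Then $\tau$ and $\sigma_f$ have the same classes $e$ and $c$ on $\calO$, and they are
homotopic there by Remark~\ref{rem:homotopy}.
Cutting off this homotopy outside a neighborhood of the absorber proves the first
assertion.
The second holds because both $a$ and $[\sigma_f]$ vanish on $\calO$.
\end{proof}

The next proposition is the core of the argument.

\begin{proposition}
\label{prop:absorb}
Let $\sigma$ be a closed form with a system of boxes consisting of pairs of holes.
Assume that $\sigma$ contains an absorber disjoint from the holes, of the first kind
if $\ell$ is trivial and of the second kind otherwise.
Then $\sigma^\flat$ is homotopic to a presymplectic form cohomologous to $\sigma$.
\end{proposition}

\begin{proof}
By passing to disjoint smaller cubes we obtain one absorber for each pair.
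So it is enough to remove one pair $j^\pm$, with data $(B,H)$, by means of one
absorber, without touching the other holes and absorbers.
We may assume that $Q$ is centered at the origin.

{\sc First step: joining the pair to the absorber.}
The complement of all holes and absorbers is connected, because each of them has
connected boundary.
If $\ell$ is non-trivial they are all balls, so the complement has the same
fundamental group as $S$.
Choose arcs $\gamma^\pm$ in this complement, from the point $v=0$,
$z=(1,0,\dots,0)$ of each sheet to the hole with the same orientation.
Transport the flat section of the absorber along $\gamma^\pm$.
With respect to the resulting sections,
\begin{equation*}
(j^\pm)^*\sigma=k^\pm\big(\omega_0+d(\kappa H\,d\theta)\big),\qquad k^\pm>0.
\end{equation*}
If $\ell$ is trivial, $k^\pm=1$.
Otherwise, the definition of a pair allows us to choose the homotopy classes of the
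arcs so that $k^+=k^-=k$.
By inserting in both arcs the same power of a loop with non-trivial holonomy, we make
$k$ as small as we like.
Reparametrizing both holes by a dilation, we recover a pair with $k^\pm=1$, in which
$B$ is replaced by $\sqrt kB$.
Thus, in all cases, we may assume that $k^\pm=1$ and that $B$ is centered on the
$z_1$-axis and lies in $\{z_1>1\}$.
For an absorber of the second kind we may also assume that
\begin{equation}
\label{eq:small}
B\subset(1,3)\times\Int Q .
\end{equation}

Let $I$ be the segment of the $z_1$-axis joining $U$ to $B$.
After shrinking $B$ slightly, the parametrizations of the sheets and of the holes are
defined near the ends of $\{0\}\times I$.
We take $\gamma^\pm$ to agree with the images of $\{0\}\times I$ near their ends.
Since $\dim S\geq4$ and the characteristic foliation has codimension at least two,
generic such arcs are embedded, disjoint, and nowhere tangent to the leaves.
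By Lemma~\ref{lem:arc}, each sheet is joined to its hole by an embedding of
$(\eta D)\times T'$ which pulls $\sigma$ back to $\omega_0$.
Here $\eta>0$ is small and $T'$ is a thin open neighborhood of $I$.

Put $T=\Int U\cup T'\cup\Int B$.
Choose a function $\delta:T\to[\eta,1]$ which equals $\eta$ on $T'$, and equals $1$
on $\{z_1\leq1/2\}$ and near the projection $T_H\subset\Int B$ of $\supp H$.
Compose the two extended parametrizations with $(v,z)\mapsto(\delta(z)v,z)$, which
preserves $\omega_0$.
We obtain an embedding in $S$ of the whole model over $T$, with $f=z_1$.
For the second model, the reservoir over $T$ is already part of the absorber,
by~\eqref{eq:small}.
This embedding pulls $\sigma$ and $\sigma^\flat$ back to
\begin{equation}
\label{eq:Omega}
\Omega=\sigma_f+d(\kappa H\,d\theta),\qquad
\Omega^\flat=\sigma_f+\kappa\,d_zH\wedge d\theta .
\end{equation}
From now on $\kappa$ stands for $\kappa(y)$ on the two ends containing the rims, and
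for zero elsewhere.
All further modifications will be compactly supported in the interior of this model.

{\sc Second step: moving the neck.}
The compact set $T_H$ lies in a ball inside the connected open set $T$.
So there is a compactly supported smooth isotopy $h_r$ of $T$, $r\in[0,1]$, with
$h_0=\mathrm{id}$ and $h_1(T_H)\subset\{z_1<-1/4\}$.
We do not ask $h_r$ to be symplectic.
Let $Y_r$ be the model associated with the submersion $f_r=z_1\circ h_r$.
Formulas~\eqref{eq:Omega}, with $f_r$ in place of $f$, define forms $\Omega_r$ and
$\Omega_r^\flat$ on $Y_r$.
The form $\Omega_r^\flat$ has rank $2q$.
This follows from Lemma~\ref{lem:model} where $\kappa=0$, and is clear in the
coordinates $(v,z)$ on the ends.

The family $Y_r$ is canonically a product near its boundary, and also outside a
compact subset of $T$.
Lift $\partial_r$ to a vector field on the total space of the family which is the
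product lift in these regions.
Its flow gives diffeomorphisms $\Phi_r:Y_0\to Y_r$.
The forms $\Omega_r$ are the restrictions of one closed form on the total space, and
its contraction with the lift vanishes in these regions.
Hence $\Phi_1^*\Omega_1-\Omega$ has a primitive compactly supported in the interior of
$Y_0$.
Moreover $\Phi_r^*\Omega_r^\flat$ is a homotopy with compact support in the interior.

{\sc Third step: spreading the monodromy over the neck.}
We now have $T_H\subset\{f_1<-1/4\}$.
Let $\kappa_1$ be the characteristic function of the neck of $Y_1$.
Then $\kappa_1H\,d\theta$ is a smooth form on $Y_1$, and we put
\begin{equation*}
\sigma'=\sigma_{f_1}+d(\kappa_1H\,d\theta).
\end{equation*}
The form $(\kappa_1-\kappa)H\,d\theta$ vanishes near the boundary of $Y_1$.
Indeed, $\kappa_1=\kappa=1$ near the rims over $T_H$, both functions vanish for $y<0$,
and $d\theta=0$ near the third boundary circle of $\Pi$.
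So $\sigma'-\Omega_1$ has a primitive compactly supported in the interior.

On the neck, $\sigma'$ is pulled back from $S^1\times T$ by the map $(\theta,z)$, so
its rank is at most $2q$.
It restricts to $\omega_0$ on the transversals on which $(x,\theta)$, or the point of
$\Pi$, is constant.
So its rank is exactly $2q$.
Elsewhere $\sigma'=\sigma_{f_1}$.
Thus $\sigma'$ is presymplectic on all of $Y_1$.
The same pointwise argument shows that the forms
\begin{equation*}
\sigma_{f_1}+\big((1-r)\kappa+r\kappa_1\big)\,d_zH\wedge d\theta,\qquad r\in[0,1],
\end{equation*}
have rank $2q$.
They join $\Omega_1^\flat$ to $\sigma'$.
Replacing $\sigma$ by $\Phi_1^*\sigma'$ on the model removes the pair, and preserves
both the cohomology class and the homotopy class.
\end{proof}

\subsection{The existence $h$-principle: the proof}

\begin{proof}[Proof of Theorem~\ref{theor:existence}]
By Proposition~\ref{prop:insert} we may assume that $\tau$ contains an absorber $Z$ of
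the appropriate kind, and that it agrees near $Z$ with a closed form in the class $a$.
Proposition~\ref{prop:boxes} gives a closed form $\sigma$ in the class $a$ which
contains the same absorber, and has a system of boxes disjoint from it, with
$\sigma^\flat$ homotopic to $\tau$.
In case (2) we have $\int_S\sigma^{q+1}=0$, because $a^{q+1}=0$.
Proposition~\ref{prop:pairs} replaces the boxes by pairs of holes, and
Proposition~\ref{prop:absorb} removes them.
The last assertion follows from Remark~\ref{rem:gotay}.
\end{proof}

\section{Spherical leaves}
\label{sec:spheres}

In this section $\ell$ is trivial.

\subsection{The inequality and its consequences: the statements}

Let $\sigma$ be a presymplectic form.
By Reeb stability, its spherical leaves fill an open subset of $S$, which fibres over
a manifold $Y$.
The form $\sigma$ descends to a symplectic form on $Y$.
We put $V(\sigma)=\int_Y\sigma^q$.
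This number is finite, because the areas of the leaves are bounded below, and it is
positive iff there is a spherical leaf.

\begin{theorem}[Obstruction]
\label{theor:inequality}
Every presymplectic form $\sigma$ on $S$, with $a=[\sigma]$, satisfies
\begin{equation}
\label{eq:inequality}
2\,|\langle c(\sigma)a^q,[S]\rangle|+q\,\langle e(\sigma)a^q,[S]\rangle
\leq2q\,V(\sigma).
\end{equation}
\end{theorem}

\begin{corollary}
\label{cor:iff}
Let $\tau$ be a formal presymplectic form, let $a\in H^2(S;\bbR)$, and assume that
\begin{equation}
\label{eq:positive}
2\,|\langle c(\tau)a^q,[S]\rangle|+q\,\langle e(\tau)a^q,[S]\rangle>0 .
\end{equation}
Then $\tau$ is homotopic to a presymplectic form in the class $a$ if and only if
$a^{q+1}=0$ and $(\tau,a)$ has a formal spherical leaf.
\end{corollary}

Now let $(M,\omega)$ be a symplectic manifold of dimension $2n=2q+4$.
A \emph{formal coisotropic immersion} is a fibrewise injective bundle map
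$F:TS\to TM$ with coisotropic images.
If it covers $f:S\to M$, we put $\tau=F^*\omega$ and $a=f^*[\omega]$.

\begin{corollary}
\label{cor:immersion}
If $a^{q+1}=0$ and $(\tau,a)$ has a formal spherical leaf, then $F$ is homotopic,
through formal coisotropic immersions, to the differential of a coisotropic
immersion.
If~\eqref{eq:positive} holds, these conditions are also necessary.
\end{corollary}

\begin{corollary}
\label{cor:homology}
Let $M$ be closed, and let $\beta\in H^2(M;\bbR)$ be Poincar\'e dual to an embedded
closed oriented coisotropic submanifold of codimension two, possibly disconnected.
Then $\beta\,[\omega]^{n-1}=0$, and either
\begin{equation*}
(n-2)\int_M\beta^2\,\omega^{n-2}\ \geq\ 2\,\Big|\int_Mc_1(M)\,\beta\,\omega^{n-2}\Big|,
\end{equation*}
or the submanifold has a spherical leaf.
On such a leaf $\omega$ and $c_1(M)$ vanish, and $\beta$ takes the value $-2$.
In particular, if $M$ is K\"ahler and $\beta$ is a non-zero class of type $(1,1)$,
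there is always a spherical leaf, and $\pi_2(M)\neq0$.
\end{corollary}

\subsection{The inequality and its consequences: the proofs}

We use the index theorem for measured foliations~\cite{Co1} (see also
\cite[Section~I.5]{Co2} and~\cite{MS}) in the following form.
Consider a foliation of a closed manifold by oriented Riemannian surfaces, with
tangent bundle $E$ and an invariant transverse measure $\Lambda$.
Let $m$ be the product of $\Lambda$ and the leafwise area.
Let $P$ be a leafwise elliptic differential operator, lifted to the holonomy covers
$G_p$ of the leaves.
Let $b_P(p)$ be the trace, at the base point of $G_p$, of the Schwartz kernel of the
orthogonal projection onto the $L^2$-kernel of $P$.
Then $\int(b_P-b_{P^*})\,dm$ equals the value of the Atiyah--Singer class of $P$ on
the Ruelle--Sullivan current of $\Lambda$.
If $P$ is the complexification of a real linear Cauchy--Riemann operator on a complex
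bundle $N$ of rank $q$, this class is $2c_1(N)+q\,e(E)$.

\begin{proof}[Proof of Theorem~\ref{theor:inequality}]
The form $\sigma^q$ defines an invariant transverse measure.
Represent $e(\sigma)$ and $c(\sigma)$ by closed forms $e$ and $c$.
For a saturated Borel set $X$, put $e_X=\int_Xe\wedge\sigma^q$ and
$c_X=\int_Xc\wedge\sigma^q$.

Let $X_0$ be the union of the leaves with compact holonomy cover, and let $X$ be its
complement.
By Reeb stability, $X_0$ is open, and near each of its leaves the foliation is the
suspension of an effective linear action of a finite group.
So almost every leaf in $X_0$ has trivial holonomy.
On such a leaf the bundle $N$ is symplectically trivial, and the integral of $e$ is
the Euler characteristic, which is positive only for spheres.
By Fubini's theorem, $c_{X_0}=0$ and $e_{X_0}\leq2V(\sigma)$.
It remains to prove that
\begin{equation}
\label{eq:noncompact}
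\pm2c_X+q\,e_X\leq0 .
\end{equation}

Choose a metric on the leaves, with rotation $j$, and a complex structure $J$ on $N$
compatible with $\sigma$.
Let $\nabla$ be the Bott connection on $N$.
It is flat along the leaves and preserves $\sigma$.
The operators
\begin{equation*}
P_\pm\xi=\nabla\xi\pm J\circ\nabla\xi\circ j
\end{equation*}
are real linear Cauchy--Riemann operators on $(N,\pm J)$.
Let $P$ be the complexification of one of them, and let $\Lambda$ be the restriction
of the transverse measure to $X$.
The index theorem gives
\begin{equation}
\label{eq:index}
\pm2c_X+q\,e_X\leq\int_Xb_P\,dm .
\end{equation}

Let $\xi$ be a real $L^2$-solution of $P_\pm\xi=0$ on some $G_p$.
In an oriented orthonormal frame, $\nabla_2\xi=\pm J\nabla_1\xi$.
Since $\nabla$ is flat and symplectic,
\begin{equation*}
d\big(\sigma(\xi,\nabla\xi)\big)
=2\sigma(\nabla_1\xi,\nabla_2\xi)\,d\mathrm{area}
=\pm|\nabla\xi|^2\,d\mathrm{area}.
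\end{equation*}
Multiply by $w^2$, where $w$ is a compactly supported function, and integrate by
parts.
We get $\int w^2|\nabla\xi|^2\leq4\int|dw|^2|\xi|^2$.
As $G_p$ is complete, it follows that $\nabla\xi=0$.
So the $L^2$-kernel of $P$ on $G_p$ has dimension at most $2q$, that is,
$\int_{G_p}b_P\leq2q$.

The invariance of $\Lambda$ means that the induced measure on the holonomy groupoid is
invariant under inversion.
Therefore
\begin{equation*}
\int_Xb_P(p)\,\mathrm{area}(G_p)\,dm(p)
=\int_X\Big(\int_{G_p}b_P\Big)\,dm(p)\leq2q\,m(X)<\infty .
\end{equation*}
For $p\in X$ the surface $G_p$ is non-compact and has bounded geometry, so its area is
infinite.
Hence $b_P=0$ almost everywhere on $X$, and~\eqref{eq:noncompact} follows
from~\eqref{eq:index}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
Sufficiency is Theorem~\ref{theor:existence}.
Conversely, a presymplectic form $\sigma$ in the given classes satisfies
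$\sigma^{q+1}=0$, and $V(\sigma)>0$ by Theorem~\ref{theor:inequality}.
Now use Remark~\ref{rem:sphere}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:immersion}]
Necessity follows from Corollary~\ref{cor:iff}.
For sufficiency, Theorem~\ref{theor:existence} gives a homotopy $\tau_r$ from $\tau$
to a presymplectic form in the class $a$.
Let $M'$ be a symplectic neighborhood of the latter, as in Remark~\ref{rem:gotay}.
The bundles $TS\oplus(\ker\tau_r)^*$ form a family of symplectic vector bundles,
containing $TS$ as a coisotropic subbundle.
The first is identified with $f^*TM$ by an extension of $F$, and the last is $TM'|_S$.
So $F$ is homotopic to the restriction of a fibrewise symplectic isomorphism
$TM'|_S\to TM$ covering $f$.
By Gromov's theorem~\cite[\S3.4.2]{Gr}, \cite[\S16.4]{EM}, such an isomorphism over a
compact submanifold of positive codimension, covering a map which matches the two
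symplectic classes, is homotopic to the differential of a symplectic immersion of a
neighborhood of the submanifold.
Restrict this immersion to $S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:homology}]
Let $S$ be a component of the submanifold, and let $\sigma=\omega|_S$.
Then $\sigma^{n-1}=0$, which gives the first assertion.
As a complex bundle, $TM|_S\cong N\oplus(E\otimes\bbC)$, so $c_1(M)|_S=c(\sigma)$.
The normal bundle of $S$ is $iE$, and the orientation of $E\oplus iE$ is opposite to
the complex one.
Hence $\beta|_S=-e(\sigma)$.
The alternative follows by summing~\eqref{eq:inequality} over the components, and the
values on a spherical leaf follow from Remark~\ref{rem:sphere}.
In the K\"ahler case $\beta$ is primitive.
If it is non-zero and of type $(1,1)$, then $\int_M\beta^2\omega^{n-2}<0$ by the Hodge
index theorem.
\end{proof}

\section{Some examples}
\label{sec:examples}

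\begin{example}
Let $Y$ be a closed connected manifold of dimension $2q$ with a non-degenerate
$2$-form, not necessarily closed.
Its pull-back to $S^2\times Y$ is a formal presymplectic form, and $S^2\times\{p\}$ is
a formal spherical leaf for every class pulled back from $Y$.
So every such class contains a presymplectic form, whether or not $Y$ is symplectic.
For instance, $S^2\times S^6$ carries an exact $2$-form of constant rank six.
\end{example}

\begin{example}
Let $S=X\#(S^2\times S^2)$, where $X$ is a closed connected oriented $4$-manifold.
Let $\Sigma$ and $\Sigma'$ be the two factor spheres.
For $q=1$ a formal presymplectic form is, up to homotopy, an oriented plane field.
By~\cite{HH}, the pairs $(e+c,e-c)$ of such fields are the pairs $(c_+,c_-)$ of
integral lifts of $w_2$ with $c_\pm^2=3\sign(S)\pm2\chi(S)$.
They can exist only if $\chi(S)\pm\sign(S)\equiv0\pmod4$.
If these congruences hold, we can take
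\begin{equation*}
c_\pm=c_X+2\,\mathrm{PD}[\Sigma']+2m_\pm\,\mathrm{PD}[\Sigma],
\end{equation*}
where $c_X$ is an integral lift of $w_2(X)$ and $m_\pm$ are suitable integers.
Then $e=2$ and $c=0$ on $\Sigma$.
So, as soon as $S$ has an oriented plane field, every class $a$ with $a^2=0$ and
$\langle a,\Sigma\rangle=0$ contains a nowhere vanishing closed form $\sigma$ with
$\sigma\wedge\sigma=0$.
\end{example}

\begin{example}
Let $S=\bbT^2\times\bbT^{2q}$, and let $a$ be the class of a positively oriented
symplectic form on the second factor.
Let $E$ be the pull-back of a complex line bundle of positive degree on $\bbT^2$.
Then $TS\cong E\oplus E^{-1}\oplus\bbC^{q-1}$, and this splitting defines a formal
presymplectic form $\tau$ with kernel $E$.
We have $a^{q+1}=0$, and $E$ is homotopic to a foliation by Thurston's theorem.
However, \eqref{eq:positive} holds and $\pi_2(S)=0$.
So $\tau$ is not homotopic to any presymplectic form in the class $a$.
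On the other hand, if we view $\tau$ as a form with values in an oriented flat line
bundle with non-trivial holonomy, it is homotopic to a presymplectic form in every
class.
\end{example}

\begin{example}
Inequality~\eqref{eq:inequality} is an equality for the product of $S^2$ and a closed
symplectic manifold.
It can also be an equality with $V(\sigma)=0$ and both terms on the left non-zero.
Let $\mathfrak o\subset M_2(\bbR)$ be an order in an indefinite rational quaternion
division algebra.
Let $\Gamma\subset SL_2(\bbR)$ be a torsion-free subgroup of finite index in its group
of units of norm one, so that $\Gamma\backslash\mathbb H$ is a closed surface, say of
genus $h$.
The group $\Gamma$ acts on $\bbT^4=M_2(\bbR)/\mathfrak o$ by left multiplication,
preserving the sum of the area forms of the two columns.
This form descends to a presymplectic form on
$\Gamma\backslash(\mathbb H\times\bbT^4)$, with $q=2$.
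The bundles $E$ and $N$ are pulled back from the surface, where they have degrees
$2-2h$ and $\pm2(h-1)$.
So equality holds.
Using several copies of $\bbT^4$ gives the same for every even $q$.
\end{example}

\begin{example}
On $\bbT^{2n}$, $n\geq3$, with $\omega=\sum dx_i\wedge dy_i$, consider the class
\begin{equation*}
\beta=[(dx_1+dx_2)\wedge(dy_1-dy_2)]+[(dx_1-dx_2)\wedge(dy_1+dy_2)].
\end{equation*}
Each summand is dual to a linear coisotropic subtorus of codimension two.
So $\beta$ is represented by an immersed coisotropic submanifold.
But $\beta=2[dx_1\wedge dy_1-dx_2\wedge dy_2]$ has type $(1,1)$.
By Corollary~\ref{cor:homology}, no non-zero multiple of $\beta$ is dual to an
embedded closed oriented coisotropic submanifold.
\end{example}

\appendix

\section{Three local lemmas}
\label{app:technical}

\begin{lemma}
\label{lem:ample}
Let $\sigma$ be a $2$-form and $u$ a non-zero covector on a Euclidean space of
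dimension $2q+2$.
The set of covectors $\eta$ such that $\sigma+u\wedge\eta$ is split is either empty,
or it contains the complement of an affine subspace of codimension at least two.
In the latter case it is connected and its convex hull is the whole space.
\end{lemma}

\begin{proof}
In an orthonormal basis adapted to $\ker u$, the forms in question are the matrices
\begin{equation*}
\mathsf A=\begin{pmatrix}\mathsf B&w\\-w^t&0\end{pmatrix},
\end{equation*}
where $\mathsf B$ is a fixed skew matrix of size $2q+1$ and $w$ is arbitrary.
The singular values of $\mathsf B$ are $0,\mu_1,\mu_1,\dots,\mu_q,\mu_q$, in increasing
order.

Assume that $\mu_1=0$.
If $\dim\ker\mathsf B\geq5$, then $\mathsf A$ has rank less than $2q$ and is never
split.
If $\dim\ker\mathsf B=3$, then $\mathsf A$ has rank $2q$ whenever $w$ is not orthogonal
to $\ker\mathsf B$.

Assume that $\mu_1>0$, and let $\xi_0$ span $\ker\mathsf B$.
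On the $2q$-dimensional orthogonal complement of $\xi_0$ in $\ker u$ we have
$|\mathsf A\xi|\geq\mu_1|\xi|$.
So $\nu_2\geq\mu_1$.
The space $\ker(\mathsf B^2+\mu_1^2)$ has dimension at least two.
Suppose that $w$ is not orthogonal to some vector $\xi_1$ in it.
Then there is a vector $\xi=\xi_0+r\xi_1$ orthogonal to $w$, and
$|\mathsf A\xi|=\mu_1|r\xi_1|<\mu_1|\xi|$.
So $\nu_1<\mu_1\leq\nu_2$, and $\mathsf A$ is split.
\end{proof}

\begin{lemma}
\label{lem:cauchy}
There are constants $\eps_0,C>0$, depending only on $q$, with the following property.
Let $\sigma$ be a closed $2$-form on an open subset of $\bbR^2\times\bbR^{2q}$, with
$|\sigma-\omega_0|\leq\eps$ and $0<\eps\leq\eps_0$.
Let $u$ be an affine function with $|du|\leq2$, and with $\partial_su=1$ or
$\partial_tu=1$.
Let $Z$ be a compact subset of the domain contained in $\{u=0\}$.
Then there is a $1$-form $\alpha$, compactly supported in any prescribed neighborhood
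of $Z\cap K(\sigma)$, such that $|d\alpha|\leq C\eps$ and
$Z\cap K(\sigma+d\alpha)=\emptyset$.
\end{lemma}

\begin{proof}
Say $\partial_su=1$.
Let $X$ be the vector field which is $\sigma$-orthogonal to $\bbR^{2q}$ and satisfies
$dt(X)=0$ and $du(X)=1$.
Then $X=\partial_s+O(\eps)$ and $\iota_X\sigma=O(\eps)$.
Moreover $\iota_X\sigma=0$ outside $K(\sigma)$.

Near $Z$, let $R$ be the retraction onto $\{u=0\}$ along the flow of $X$.
Integrating $\iota_X\sigma$ along the flow lines from $\{u=0\}$ gives a $1$-form
$\alpha_0$ with $d\alpha_0=\sigma-R^*\sigma$.
On $\{u=0\}$ we have $\alpha_0=0$ and $d\alpha_0=du\wedge\iota_X\sigma$.
So, sufficiently close to $\{u=0\}$,
\begin{equation*}
|\alpha_0|\leq C'\eps|u|,\qquad|d\alpha_0|\leq C'\eps,
\end{equation*}
with $C'=C'(q)$.
Also, $\alpha_0$ vanishes near each point of $Z\smallsetminus K(\sigma)$.

Let $w$ be a cut-off function which equals $1$ near $Z\cap K(\sigma)$ and is compactly
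supported in the prescribed neighborhood and in the domain of $\alpha_0$.
Let $w_0$ be a fixed cut-off function on $\bbR$, equal to $1$ near $0$.
Put $\alpha=-w\,w_0(u/\eta)\,\alpha_0$.
The derivative of $w$ contributes $O(\eta)$ to $d\alpha$, and the other terms are
bounded by a multiple of $\eps$ depending only on $q$.
So $|d\alpha|\leq C\eps$ for $\eta$ small.
Near $Z\cap K(\sigma)$ we have $\sigma+d\alpha=R^*\sigma$, whose $(q+1)$-th power
vanishes because $\{u=0\}$ has dimension $2q+1$.
Near the other points of $Z$ the form is unchanged.
\end{proof}

\begin{lemma}
\label{lem:arc}
Let $\sigma$ be a closed real $2$-form of rank $2q$ on an oriented manifold of
dimension $2q+2$, and let $I\subset\bbR^{2q}$ be a segment.
Let $j$ be a germ of diffeomorphism at the two ends of
$\{0\}\times I\subset\bbR^2\times\bbR^{2q}$, with $j^*\sigma=\omega_0$, which preserves
the orientation at both ends or reverses it at both ends.
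Let $\gamma$ be an embedded arc, nowhere tangent to $\ker\sigma$, which agrees with
$j(\{0\}\times I)$ near its ends.
Then $j$ extends to a diffeomorphism from a neighborhood of $\{0\}\times I$ onto a
neighborhood of $\gamma$, with $j^*\sigma=\omega_0$.
\end{lemma}

\begin{proof}
The complements of $\ker\sigma$ containing $\dot\gamma$ form an affine space at each
point.
So $\gamma$ lies in a $2q$-dimensional submanifold $T$, transverse to $\ker\sigma$,
which agrees with $j(\{0\}\times\bbR^{2q})$ near the ends.
This submanifold is symplectic.
The stabilizer of a non-zero vector in $Sp(2q,\bbR)$ is connected.
So the differential of $j$ extends to a symplectic isomorphism from $T\bbR^{2q}|_I$ to
$TT|_\gamma$ which is compatible with a parametrization of $\gamma$.
By Moser's argument relative to the ends, $j(0,\cdot)$ extends to a symplectomorphism
from a neighborhood of $I$ onto a neighborhood of $\gamma$ in $T$.

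By the assumption on orientations, $j_*\partial_s$ and $j_*\partial_t$ extend to a
frame $X_1,X_2$ of $\ker\sigma$ near $\gamma$.
Define $j(s,t,z)$ to be the image of $j(0,z)$ under the time-one flow of $sX_1+tX_2$.
This agrees with the given map near the ends.
It sends the planes $z=\mathrm{const}$ into leaves, so $j^*\sigma=\omega_0$.
\end{proof}

\end{document}
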